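\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Emb}{Emb}
\newcommand{\V}[1]{\mathsf{#1}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title[Wandering curves with five post-critical points]{The sharp threshold for finite curve attractors: wandering curves and universal computation with five post-critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bartholdi, Dudko, and Pilgrim proved that a non-Latt\`es rational map with four post-critical points has a finite curve attractor. We show that four is the exact threshold. For every $N\ge5$ we construct a hyperbolic rational map with exactly $N$ post-critical points that has a wandering simple closed curve, and for which no algorithm decides whether a given curve is periodic. The proof realizes an arbitrary register machine in the pullback relation on curves in the five-punctured sphere.
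\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a rational map with finite post-critical set $P_f$. By a \emph{curve} we mean a homotopy class of essential simple closed curves in $\hat{\mathbb C}\setminus P_f$. A curve $\gamma$ \emph{pulls back} to $\gamma'$ if a component of $f^{-1}(\gamma)$ represents $\gamma'$. An \emph{orbit} is a sequence of curves, each of which pulls back to the next. A curve is \emph{periodic} if it recurs in one of its orbits, and \emph{wandering} if it has an infinite orbit without repetitions. Taking preimages unwinds a curve, and forgetting the punctures $f^{-1}(P_f)\setminus P_f$ shortens it. In this article we determine for which sizes of $P_f$ the second effect must win.

\subsection*{The finite curve attractor conjecture}
A \emph{finite curve attractor} is a finite set of curves that contains a tail of every infinite orbit.

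\begin{conjecture}[Pilgrim, see \cite{Pil,BDP}]\label{conj}
Every post-critically finite rational map that is not a Latt\`es map has a finite curve attractor.
\end{conjecture}

The conjecture holds for polynomials \cite{BLMW,WZ}, for critically fixed maps \cite{Hlu}, and for certain gluings of polynomials \cite{Wu}. Bartholdi, Dudko, and Pilgrim proved it whenever $|P_f|=4$, and outlined a strategy for larger $P_f$ \cite{BDP}. For arbitrary $P_f$, Kahn and Park extended the pullback to measured foliations. They showed that the limit measures arising from a counterexample give no mass to geodesically recurrent foliations \cite{KP}.

\subsection*{The threshold is five}
The conjecture can fail in two ways: through a wandering curve, or through infinitely many periodic curves. Both occur as soon as there is a fifth point.

\begin{theorem}\label{thm:main}
For every $N\ge5$ there is a rational map $f$ whose post-critical set consists of exactly $N$ superattracting fixed points, such that the following hold.
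\begin{enumerate}
\item There is a wandering curve. Moreover, there is an orbit $(\delta_t)_{t\ge0}$ with
\[
\limsup_{t\to\infty}\frac1t\log|\delta_t|>0,
\]
where $|\cdot|$ denotes the length of a shortest representative in a fixed spine.
\item There are infinitely many periodic curves.
\item No algorithm decides whether a curve, given as a word in $\pi_1(\hat{\mathbb C}\setminus P_f)$, is periodic.
\end{enumerate}
\end{theorem}

There are no curves when $|P_f|\le3$. Together with \cite{BDP}, Theorem \ref{thm:main} therefore settles the conjecture for every size of the post-critical set.

\begin{corollary}
Conjecture \ref{conj} holds for all maps with $|P_f|=N$ if and only if $N\le4$. The threshold is the same for hyperbolic maps.
\end{corollary}

The degree of our map is very large and we do not estimate it. We make no claim about maps of small degree.

\subsection*{Simulation of Conway maps}
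A \emph{Conway map} is a function $g\colon\mathbb Z_{>0}\to\mathbb Z_{>0}$ with $g(n)=\theta_jn$ for $n\equiv j\pmod m$, where the \emph{multipliers} $\theta_0,\dots,\theta_{m-1}$ are positive rationals. Such maps simulate register machines \cite{Con}. Theorem \ref{thm:main} is deduced from the following.

\begin{theorem}\label{thm:sim}
Let $g$ be a Conway map with multipliers at most $5/4$, and let $N\ge5$. There are a rational map whose post-critical set consists of $N$ superattracting fixed points, constants $n_0$ and $C$, and a computable sequence of curves $(\gamma_n)_{n\ge n_0}$ with $|\gamma_n|\ge2^n$, such that the following holds. Whenever $n,g(n)\ge n_0$, some orbit leads from $\gamma_n$ to $\gamma_{g(n)}$ in at least one and at most $Cn$ steps.
\end{theorem}

\subsection*{Outline and sources of the method}
We store integers as exponents of Dehn twists. The curves in our orbits have the form $T_\xi^t(\delta)$. Each pullback removes one digit of $t$, and this digit selects the operation applied to $\delta$. Thus $t$ is a program, which must write its successor before it runs out. Moving twists from one curve to another loses a definite proportion of their digits. We recover more than this loss by applying a map of the pillowcase many times and then applying its inverse (Lemma \ref{lem:amp}).

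With five points there is only one pair of points behind which the pillowcase maps can be hidden, and there are at most two disjoint curves. Three devices deal with this. All four corners of the pillowcase are sent to that pair (Section \ref{sec:five}). Small branched discs reconnect the lifts of a curve near its preimages (Lemma \ref{lem:grid}). The new program is written by repeated doubling, which needs only two disjoint curves (Section \ref{sec:program}).

Several ingredients have earlier sources. The description of long curves by a few large twists, and the special role of pieces covered by torus maps, are taken from the strategy in \cite{BDP}. Proposition \ref{prop:realize} combines a planar form of M.~Hall's completion of an immersed graph \cite{Hal,Sta} with D.~Thurston's criterion for rationality \cite{Thu}. Lemma \ref{lem:amp} rests on the exponential distortion of unipotent elements in $S$-arithmetic groups \cite{LMR}. The encoding of machines by integers is due to Minsky and Conway \cite{Min,Con}. Obstructed branched coverings with wandering curves appear in \cite{Pil}, and undecidability results for contracting self-similar groups appear in \cite{BM}.

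\subsection*{Notations}
We write $S^2$ for the quotient of $\mathbb R^2$ by the group generated by $-\mathrm{id}$ and the translations in $2\mathbb Z^2$. Its \emph{corners} are $z_1=(0,0)$, $z_2=(1,0)$, $z_3=(0,1)$, and $z_4=(1,1)$.

$P=\{z_0,\dots,z_4\}$, where $z_0$ lies inside the \emph{front} square $[0,1]^2$.

The \emph{slit} is the segment $z_0z_1$.

$\alpha,\beta,\xi,\omega$: the curves surrounding the \emph{top} side $z_1z_2$, the \emph{bottom} side $z_3z_4$, the left side $z_1z_3$, and the right side $z_2z_4$. Each of $\alpha,\beta$ crosses each of $\xi,\omega$.

$T_\zeta$: the Dehn twist about $\zeta$. All twists have the same handedness.

$\val$: the $5$-adic valuation.

The \emph{size} of a graph is its total number of vertices and edges.

\section{Charts}\label{sec:charts}

A chart is a finite piece of a branched covering that has yet to be constructed. In this section we show that a sufficiently long and narrow chart is part of a rational map.

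A \emph{spine} is a connected graph in $S^2\setminus P$, with all valences at least three, each of whose faces contains exactly one point of $P$.

\begin{defn}[Chart]
A \emph{chart} over a spine $\Gamma$ is a finite connected graph $\Theta\subset S^2\setminus P$ with a map $\iota\colon\Theta\to\Gamma$ that sends edges to edges, is injective on the half-edges at each vertex, and preserves their cyclic order. The chart \emph{takes $\gamma$ to $\gamma'$} if some loop in $\Theta$ represents $\gamma'$ in $S^2\setminus P$ while its $\iota$-image represents a nonzero power of $\gamma$.
\end{defn}

We only consider charts that take some curve to a curve, and we move them freely by isotopy in $S^2\setminus P$.

\begin{defn}[Bundled chart]
Let $\Sigma\subset S^2\setminus P$ be a finite graph, with a regular neighborhood divided into vertex discs and edge bands. A chart is \emph{bundled on $\Sigma$ along $\zeta$}, with \emph{width} $k$ and \emph{length} $L$, if it lies in this neighborhood and meets each band as follows. The intersection consists of at least one and at most $k$ disjoint paths joining the ends of the band. Each path has only vertices of valence two, and its image follows the reduced loop of $\zeta$ for at least $L$ periods.
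\end{defn}

We also allow $\zeta$ to be $\alpha$ on some bands and $\beta$ on the others.

Any two spines are related by collapsing and expanding edges. When an edge is collapsed, we collapse its lifts in $\Theta$. When a vertex is expanded, we insert a lift of the new edge at each vertex above it that has half-edges on both sides. This produces a chart that takes the same curves to the same curves. An unbranched path stays unbranched, except possibly at its ends. Hence a fixed change of spine preserves bundled charts and decreases their length by at most a constant.

\begin{prop}[Realization]\label{prop:realize}
For every $\Sigma$ and $N\ge5$ there is $C$ with the following property. Suppose that a chart is bundled on $\Sigma$ along $\xi$, with width $k$ and length $L\ge Ck$. Then there is a rational map, whose post-critical set consists of $N$ superattracting fixed points, under which $\gamma$ pulls back to $\gamma'$ whenever the chart takes $\gamma$ to $\gamma'$.
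\end{prop}

Here the post-critical set is identified with a set $P'$ obtained by adding $N-5$ points to $P$ in a small disc about $z_0$. The given chart and curves are kept outside this disc.

\begin{proof}
Change the spine to a rose with petals around $z_1,\dots,z_4$, in which $\xi$ is the product of two adjacent petals. Add a petal around each new point, and call the result $R$. The letter $C$ denotes constants depending only on $\Sigma$ and $N$.

For each $z\in P'$, draw a small cycle around $z$ that covers the boundary of the face of $z$ in $R$ with degree $\lceil L\rceil$. Choose a band adjacent to the face of $\Sigma$ containing $z$. Its outermost path has an unused half-edge pointing into that face in every period. Join such a half-edge, far from the ends of the band, to an unused half-edge on the outside of the new cycle, by a path reading a reduced word. Put this path into a new vertex disc that cuts across the band. The enlarged chart lies in a neighborhood of a graph $\Sigma'$ depending only on $\Sigma$ and $N$. Each band contains at most $k$ unbranched paths, each of length at least $L/C$.

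Now consider a maximal path that lies over a single petal and is not a cycle. We allow a single vertex. No edge leaves this path on the side of the petal's face. So we can close it up by one more edge over that petal, drawn parallel and close to it on that side. After all such paths are closed, we have a planar graph $R_1$ with a covering $R_1\to R$ that preserves cyclic orders. Extend it over each face by a power map, to obtain a branched covering $f\colon S^2\to S^2$ with critical values in $P'$. Each $z\in P'$ is alone in the face bounded by its cycle, and we take it as the center of that face. Then $z$ is a fixed critical point, so $P_f=P'$.

If the chart takes $\gamma$ to $\gamma'$, then $\gamma'$ is homotopic to a power of a component of $f^{-1}(\gamma)$. Simple closed curves are primitive, so $\gamma$ pulls back to $\gamma'$.

We use the following case of \cite[Theorem 1]{Thu}. Give all edges of $R$ and $R_1=f^{-1}(R)$ length one, and suppose that every cycle of $f$ in $P'$ contains a critical point. If the inclusion $R_1\subset S^2\setminus P'$ is homotopic to a piecewise linear map $\phi\colon R_1\to R$ with
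\[
\Emb(\phi):=\operatorname*{ess\,sup}_{y\in R}\sum_{\phi(x)=y}|\phi'(x)|<1,
\]
then $f$ is equivalent to a rational map.

Let $\phi$ collapse everything in the vertex discs of $\Sigma'$, together with the first and last edge of each path in a band. Each band determines an edge path in $R$ of length at most $C$. Send the rest of each path in the band along it at constant speed. Send each closing edge along the image of the path that it closes. That path is either collapsed or a single edge, since a band following $\xi$ or the outer face never repeats a petal consecutively. Thus $|\phi'|\le C/L$, and almost every point has at most $Ck$ preimages. Hence $\Emb(\phi)\le C^2k/L$, which is less than one when $L/k$ is large.
\end{proof}

\section{Charts and Dehn twists}\label{sec:glue}

In this section we turn a chart that lifts $\gamma$ into one that lifts $T_\zeta^t\gamma$. We then combine several charts, so that the residue of $t$ selects among them.

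\subsection{Gluing long cycles}\label{subsec:glue}
Suppose that $\zeta$ is a cycle in $\Gamma$ bounding a disc made of two faces and one edge between them, the \emph{inner edge}. Let $\Theta$ be a chart with no closed lift of $\zeta$. The components of $\iota^{-1}(\zeta)$ are paths or vertices, called \emph{segments}. The components of the preimage of $\zeta$ together with its inner edge are called \emph{islands}. Lifts of the inner edge are called inner, and edges outside the islands are called \emph{outer}.

Let $\tau$ be a disjoint union of circles, or an arc joining two points of $P$, that meets $\Theta$ transversely and only in inner edges. Take the boundary of a regular neighborhood of the union of $\tau$ and all islands, and push it onto the outer sides of the segments. Discard the components that contain no segment. We obtain disjoint circles such that each segment lies on exactly one of them. Inner edges leave each circle on one side and outer edges leave it on the other.

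Cut the sphere along such a circle $\sigma$. Each segment on $\sigma$ splits into an \emph{inner foot} and an \emph{outer foot}. Insert a cycle covering $\zeta$ with degree $D_\sigma$. Identify the outer feet with disjoint subpaths of this cycle, in their cyclic order and compatibly with $\iota$. Attach each inner foot $t_\sigma$ periods away from its outer foot, in the direction of twisting. This is possible once $D_\sigma$ is at least three times the total size of the segments on $\sigma$. Inner and outer edges use different half-edges, so the result is a chart. We embed it with the edges on one side turning back by the fraction $t_\sigma/D_\sigma$ to their old positions.

Whenever a loop in $\Theta$ passes between an outer and an inner edge, let it run $t$ periods along the new cycle. This changes its image by $T_\zeta^t$. It gives a closed loop if $t\equiv t_\sigma\pmod{D_\sigma}$ for every $\sigma$. For such $t$, if $\Theta$ takes $\gamma$ to $\gamma'$, then
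\begin{equation}\label{eq:glue}
\text{the new chart takes}\quad T_\zeta^t\gamma\quad\text{to}\quad\prod_\sigma T_\sigma^{(t-t_\sigma)/D_\sigma}\,\gamma'.
\end{equation}
Null-homotopic circles contribute nothing to the product.

The construction applies to $\alpha$ and $\beta$ simultaneously, over a spine in which they are disjoint cycles.

\subsection{Rich charts}
A \emph{cut} for $\zeta$ is an arc with endpoints in $P$ that meets $\Theta$ transversely and only in inner edges.

\begin{defn}[Rich chart]
Let $\mu\subset S^2$ be a tree with vertex set $P$, and let $L\ge3$. A chart with no closed lift of $\zeta$ is \emph{$(L,w)$-rich for $\zeta$ along $\mu$} if each edge of $\mu$ can be replaced by at least $L$ parallel cuts such that
\begin{enumerate}
\item all the cuts have disjoint interiors, and no island meets two of them;
\item the islands that meet any one cut have total size at most $w$.
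\end{enumerate}
For the pair $(\alpha,\beta)$ we require cuts for $\alpha$ and for $\beta$ to alternate.
\end{defn}

We regard a rich chart as lying in a neighborhood of the rose dual to $\mu$, with the cuts running across the bands. Each island then lies in a disc disjoint from $P$.

\begin{lem}\label{lem:rich}
Suppose that a chart has no closed lift of $\zeta$ and is bundled on $\Sigma$, with width $k$ and large length $L$, along fixed curves that cross $\zeta$. Then it is $(L/C,Ck)$-rich for $\zeta$ along a tree $\mu$. Here $\mu$ and $C$ depend only on $\Sigma$, the spine, and these curves. The same holds for the pair $(\alpha,\beta)$.
\end{lem}

\begin{proof}
Choose $\mu$ transverse to $\Sigma$ and disjoint from its vertices. Give each crossing its own portion of the band. Every period of a path in the band contains an inner edge and an outer edge, so the islands along the path have bounded size. The paths can be slid independently until inner edges from distinct islands line up across the band.
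\end{proof}

\subsection{Selecting a chart by a residue}

\begin{prop}\label{prop:select}
Fix trees $\mu_1,\dots,\mu_s$ and a simple closed curve $\sigma$, possibly null-homotopic. There are a constant $C$ and a graph $\Sigma$ with the following property. Let $k\ge2$ be even, and let $\Theta_i$ be $(Ck,w)$-rich for $\zeta$ along $\mu_i$. Suppose that integers $D,t_1,\dots,t_s$ satisfy
\[
t_1\ge Cw,\qquad t_{i+1}-t_i\ge Cw,\qquad t_s\le D/C.
\]
Let $D_i$ be a multiple of $D$ that is at least three times the size of every island of $\Theta_i$. Choose a class $\mathcal R_i$ modulo $D_i$ that reduces to $t_i$ modulo $D$.

Then there is a chart, bundled on $\Sigma$ along $\zeta$ with width $k$ and length $t_1/2$, that takes
\[
T_\zeta^t\gamma\quad\text{to}\quad T_\sigma^{k\fl{t/D}}\gamma'
\]
whenever $t\in\mathcal R_i$ and $\Theta_i$ takes $\gamma$ to $\gamma'$.
\end{prop}

\begin{proof}
{\bf (Step 1)} Put the roses dual to the $\mu_i$ in general position. Let $\Sigma_0$ be their union, with the double points as additional vertices. By finger moves, make $\sigma$ pass through every double point and cross the interior of every edge of $\Sigma_0$. At a double point, $\sigma$ can pass through either pair of opposite quadrants. Choose the pair for which, as we move across $\sigma$, the strand of larger index overtakes the other in the direction of twisting. Call the points of $\sigma\cap\Sigma_0$ \emph{sites}. The part of $\Sigma_0$ in each closed side of $\sigma$ is a disjoint union of stars. All of this depends only on $\sigma$ and the $\mu_i$.

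{\bf (Step 2)} Apply Section \ref{subsec:glue} to $\Theta_i$, with $\tau$ consisting of $k/2$ parallel copies of $\sigma$ that cross the bands along distinct cuts. We do not use the first or last cut of a band. This gives $k$ circles parallel to $\sigma$, called \emph{layers}. All other circles are null-homotopic. Move the charts by isotopy so that they have the same layers, lying in a thin collar of $\sigma$, and are disjoint outside this collar. Give every layer degree $D$, with displacement $t_i$ for $\Theta_i$. Give the other circles of $\Theta_i$ degree $D_i$ and displacement in $\mathcal R_i$.

Number the layers across the collar, so that each has a near side and a far side. Divide each layer into equal intervals, one for each site. On either side of a layer, the feet from one band occupy at most $3w$ periods. At an ordinary site, put the near feet at the beginning of its interval.

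Consider a double point of $\Theta_i$ and $\Theta_j$, where $i<j$. On the first layer, put the near feet of $\Theta_j$ first and those of $\Theta_i$ immediately after. Since $t_j-t_i\ge Cw$, the far feet are disjoint and come in the opposite order. On each remaining layer, put the near feet of $\Theta_i$ first, so that the order is preserved. Thus the two bands exchange places at the first layer without meeting.

The union is a planar graph, and hence a chart. All feet stay in the interval of their site, so its restriction to each $\Theta_i$ is embedded as in Section \ref{subsec:glue}. The formula follows from \eqref{eq:glue}.

{\bf (Step 3)} For each star on the near side, form a vertex disc from the part of the chart along the star and the short stretches of the first layer that carry its near feet. For each star on the far side, do the same with the far feet. In the latter disc also include, at each of its sites, the pieces between the layers and the stretches of the other layers spanned by the feet.

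These discs are disjoint, because $t_1\ge Cw$ separates near feet from far feet on the first layer. What remains consists of unbranched subpaths of the layers, each at least $t_1/2$ periods long. They occur singly on the first layer, and in parallel families of $k-1$ on the others. Their arrangement is a graph $\Sigma$ determined by Step 1.
\end{proof}

We need a variant with one chart and several target curves.

\begin{prop}\label{prop:several}
Let $\mathcal Z$ be $\{\omega\}$ or $\{\alpha,\beta\}$. Fix a tree $\mu$ and a nonempty family of disjoint simple closed curves $\sigma_j$, each labeled by some $\zeta_j\in\mathcal Z$. The $\sigma_j$ may be parallel or null-homotopic. There are $C$ and $\Sigma$ with the following property.

Let the $k_j\ge2$ be even, with sum $k$. Let $\Theta$ be $(Ck,w)$-rich for $\mathcal Z$ along $\mu$, with all islands of size at most $w$. Suppose that $Cw\le t_\zeta\le D_\zeta/C$ for each $\zeta\in\mathcal Z$. Then there is a chart, bundled on $\Sigma$ along $\mathcal Z$ with width $k$ and length $\min t_\zeta/2$, that takes
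\[
\prod_\zeta T_\zeta^{a_\zeta}\,\gamma\quad\text{to}\quad\prod_jT_{\sigma_j}^{k_j\fl{a_{\zeta_j}/D_{\zeta_j}}}\gamma'
\]
whenever $\Theta$ takes $\gamma$ to $\gamma'$ and $a_\zeta\equiv t_\zeta\pmod{D_\zeta}$. It has no closed lift of any of $\alpha,\beta,\xi$ that crosses a member of $\mathcal Z$.
\end{prop}

\begin{proof}
Repeat the previous proof with a separate collar for each $\sigma_j$, using cuts for $\zeta_j$ there. There are no double points, and the stars are now the pieces into which $\bigcup\sigma_j$ cuts the rose. On each null-homotopic circle, put the outer feet within $t_\zeta/2$ periods. Then on every new cycle the inner feet are at least $t_\zeta/2$ periods away from the outer feet. A closed lift of a curve crossing $\zeta$ would pass from an outer edge to an inner edge, and so would follow $\zeta$ for that long. This is impossible for $\alpha,\beta,\xi$ when $C$ is large.
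\end{proof}

\section{Two families of charts}\label{sec:five}

The four sides of the pillowcase and the four segments from $z_0$ to the corners divide $S^2$ into five regions. These are the back square $\V O$ and the triangles $\V N,\V E,\V S,\V W$ on the top, right, bottom, and left sides. Let $\Gamma$ be the dual graph. It is a spine containing each of $\alpha,\omega,\beta,\xi$ as a cycle, with inner edges $\V{ON},\V{OE},\V{OS},\V{OW}$ respectively. The slit crosses only the edge $\V{NW}$. Let $\Gamma_0$ be $\Gamma$ with this edge removed. Let $\Delta$ be the disc formed by a neighborhood of $\Gamma_0$ and the faces of $z_2,z_3,z_4$.

\subsection{Slopes and hooks}
A curve disjoint from the slit is determined by its \emph{slope}, a primitive integer vector up to sign. The slopes of $\beta$ and $\omega$ are $(1,0)$ and $(0,1)$. We fix the handedness of twists so that $T_\beta(x,y)=(x+2y,y)$ and $T_\omega(x,y)=(x,y-2x)$. Then
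\begin{equation}\label{eq:slope}
[b,e]:=T_\beta^bT_\omega^e(\beta)\quad\text{has slope}\quad(1-4be,\,-2e).
\end{equation}

\begin{defn}[Hook]
A \emph{hook} is the boundary of a neighborhood of an arc from $z_2$ to $z_3$ that crosses the slit exactly once, from $\V N$ to $\V W$.
\end{defn}

If the slit is collapsed to $z_1$, the two halves of this arc become arcs from $z_1$ to $z_2$ and to $z_3$ with disjoint interiors. Their slopes $\mathbf u$ and $\mathbf s$ satisfy
\[
\mathbf u\equiv(1,0),\quad\mathbf s\equiv(0,1)\pmod2,\qquad\det(\mathbf u,\mathbf s)=\pm1.
\]
Fix a hook $\chi$ with $\mathbf s=(0,1)$. Then $T_\beta^b\chi$ is a hook with $\mathbf s=(2b,1)$.

\subsection{Pillow charts}
Let $p,q$ be odd integers with $q\ge100$ and $q/3<p\le q$. We consider four operations, each with a pair of integers $(h,v)$.
\begin{itemize}
\item \emph{Transfer}, $(h,v)=(q,1)$, and \emph{Back}, $(h,v)=(q,p)$. The curve of slope $(x,y)$ goes to the curve whose slope is proportional to $(vx,hy)$.
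\item \emph{Out}, $(h,v)=(p,q)$. A hook with $\mathbf s=(x,y)$ goes to some hook with $\mathbf s=(vx,hy)$, provided that the latter vector is primitive.
\item \emph{Switch}, $(h,v)=(q,q)$. A hook goes to the curve of slope $\mathbf u$.
\end{itemize}

Let $\Lambda(x,y)=(2hx,2vy)$. We take the slit so short that it misses $\Lambda^{-1}(\Gamma_0)$, which is then a chart. Its faces over the slit are called \emph{holes}. They contain the grid points $(i/h,j/v)$. All four corners lie in holes, and $z_0$ shares a hole with $z_1$. A \emph{port} is a vertex over $\V N$ or $\V W$ on the boundary of a hole. A corner hole has one port of each kind, and every other hole has two of each kind.

We add connections inside the holes. Color the $\V N$-ports black and the $\V W$-ports white. A \emph{wiring} is a plane bipartite graph drawn in the holes, away from $P$, with at most one edge at each port and with colors that agree with those of the ports. It defines a larger chart as follows. Replace each black vertex of valence $l$, other than a port, by the $l$-fold cyclic cover of $\Delta$ branched at $z_2$. This is a small disc containing a lift of $\Gamma_0$, and we attach the $l$ edges at its $l$ vertices over $\V N$. Treat the white vertices in the same way, using $z_3$ and $\V W$. Map the edges of the wiring to $\V{NW}$.

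\begin{lem}\label{lem:grid}
Each of the four operations is performed by $\Lambda^{-1}(\Gamma_0)$ together with a wiring that has bounded size in each hole.
\end{lem}

\begin{proof}
Transfer and Back need no wiring.

Represent the arc of a hook by the edge $\V{NW}$ and two halves in $\Delta$. In each new disc, one of the halves lifts to a star joining the attached edges. In $\Lambda^{-1}(\Delta)$ the lifts of the halves join in pairs. They form \emph{$\mathbf u$-arcs} between $\V N$-ports and \emph{$\mathbf s$-arcs} between $\V W$-ports. These connect holes whose indices $(i,j)$ differ by $\pm\mathbf u$ and $\pm\mathbf s$ respectively. Consider a component of the union of these arcs and the wiring in which every port carries an edge of the wiring. Each boundary curve of a neighborhood of this component covers the hook. It is homotopic into the chart, since the faces over $z_2,z_3,z_4$ contain no point of $P$.

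For Switch, join the two $\V N$-ports in every hole other than the corners. The $\mathbf u$-arcs along the line $\det(\mathbf u,(i,j))=1$ miss the corners, where the determinant is divisible by $q$. They close up to a curve of slope $\mathbf u$.

For Out, use the following wiring.
\begin{enumerate}
\item In each hole with $i$ odd, join all ports by a tree. In the hole of $z_2$, attach to this tree a loop around $z_2$ alone.
\item In each hole with $i$ even that is not a corner, join the two $\V W$-ports, and attach a dead end to each $\V N$-port.
\item In the hole of $z_3$, join the $\V W$-port to a loop around $z_3$, and attach a dead end to the $\V N$-port.
\item In the hole of $z_1$, join the two ports by a path that crosses the slit once, from its $\V N$ side to its $\V W$ side.
\end{enumerate}
Since $h,v$ are odd and $(vx,hy)$ is primitive, the $\mathbf s$-arcs join into exactly two paths of slope $(vx,hy)$. The first runs from the hole of $z_1$ to that of $z_3$ through all holes with $i$ even. The second runs from the hole of $z_2$ to that of $z_4$ through all holes with $i$ odd. Each $\mathbf u$-arc is attached to the second path at one end. Its other end is dead, except for the $\mathbf u$-arc ending in the hole of $z_1$, which is joined to the first path.

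The union is therefore a tree with loops around $z_2$ and $z_3$. Its outer boundary surrounds an arc from $z_2$ to $z_3$ that crosses the slit once and then follows the first path. This is the required hook.
\end{proof}

\begin{prop}[Pillow charts]\label{prop:pillow}
There are a constant $C_0$ and a tree $\mu_0$, independent of $p$ and $q$, with the following property. Let $C_0q\le t_0\le M/2$. For each of the four operations $\gamma\mapsto\gamma'$ there is a chart that takes
\[
T_\alpha^a\gamma\quad\text{to}\quad T_\alpha^{\fl{a/M}}\gamma'\qquad\text{whenever }a\equiv t_0\pmod M.
\]
It is $(q/10,C_0q)$-rich for $\xi$ along $\mu_0$, and its $\xi$-islands have size at most $C_0$.
\end{prop}

\begin{proof}
{\bf (Step 1)} Start with the chart of Lemma \ref{lem:grid}, after subdividing each edge of the wiring into $21$ edges. In $\Lambda^{-1}(\Gamma_0)$, an $\alpha$-island is the boundary of a face over $z_2$ with two pendant edges. The $\xi$-islands surround the faces over $z_3$ in the same way. An $\alpha$-island cannot connect two attached edges of a white disc, because that disc is unbranched over $z_2$. Likewise a $\xi$-island cannot pass through a black disc. So all these islands have bounded size, and neither $\alpha$ nor $\xi$ has a closed lift.

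Outside the holes, horizontal grid lines cross only edges over $\V{ON}$, and vertical grid lines cross only edges over $\V{OW}$. Inside a hole, a path can cross any wire at a black disc of valence two, by following the two lifts of the top side. It then crosses only edges over $\V{ON}$. We always cross wires in this way.

{\bf (Step 2)} Apply Section \ref{subsec:glue} to $\alpha$, with $\tau$ the top side, and give all circles degree $M$ and displacement $t_0$. One circle, the \emph{top circle}, is isotopic to $\alpha$ and carries $O(q)$ segments. The others are null-homotopic and carry a bounded number of segments. Equation \eqref{eq:glue} gives the stated formula.

Call the stretch between consecutive outer feet a \emph{gap}, and place the feet as follows. On each cycle one gap is \emph{large} and takes up all the unused length. On the top circle this is the gap passing around $z_1$. The gap passing around $z_2$ has $5q$ periods, and the remaining gaps of the top circle have between two and three. On a null-homotopic circle, the gaps other than the large one have $5q$ periods. For $C_0$ large, all inner feet of a cycle then lie in its large gap, more than $5q$ periods from the ends of that gap. Thus everything inside a circle has been moved aside, leaving a \emph{free face} that is adjacent to all outer feet and all gaps. The free face of the top circle contains $z_1$.

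Each period of $\alpha$ contains edges that are outer for $\xi$, so a $\xi$-island cannot traverse a gap. Hence the $\xi$-islands still have bounded size, and $\xi$ still has no closed lift.

{\bf (Step 3)} Each period of an unbranched stretch of a new cycle contains an edge over $\V{OW}$ in an island of its own. So a long stretch can be crossed by many cuts. A path that crossed an $\alpha$-island enclosed by a null-homotopic circle can now enter and leave the free face instead, through gaps or through its old edges over $\V{OW}$. It then meets only edges over $\V{OW}$, and its homotopy class is unchanged. In particular, wires do not obstruct cuts.

From $z_0$ we reach the outside of the large gap of the top circle. Crossing that gap away from the inner feet gives $q/10$ cuts to $z_1$. Crossing it between the two inner feet adjacent to $z_2$ gives $q/10$ cuts to $z_2$.

Next, start at $z_1$, move through the free face of the top circle, descend along one of the $h-1$ interior vertical grid lines of the front square, and follow the bottom side. Use the lines in the left half to reach $z_3$ and those in the right half to reach $z_4$. Outside the top row, the $\alpha$-islands on these routes are enclosed by null-homotopic circles, so the routes give cuts. Distinct vertical lines meet distinct $\xi$-islands. We obtain at least $q/10$ cuts to each of $z_3$ and $z_4$, and each meets $O(h+v)$ islands.

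The four families are disjoint, and their homotopy classes do not depend on the parameters. They define $\mu_0$.
\end{proof}

\subsection{Register charts}
Let $d$ be a power of $3$. For $A\equiv4\pmod d$, put
\[
[A;b,e]:=T_\alpha^{(A-4)/d}[b,e].
\]
We call $A,b,e$ the \emph{registers}. The next proposition allows us to copy, add, and discard them.

A \emph{layout} consists of a curve $\gamma_*$ and two nonempty families of simple closed curves $(\sigma_j)$ and $(\sigma'_j)$. The curves within each family are disjoint, and may be parallel or null-homotopic. Each $\sigma_j$ is labeled by a register $z_j^*\in\{A,b\}$.

\begin{prop}[Register charts]\label{prop:register}
For every layout there are $C$ and a tree $\mu$ with the following property. For $z\in\{A,b,e\}$ let $1\le\rho_z\le d/C$ be integers. Let $k_j,k_j'\ge2$ be even, with total sum $k$, and let $L\ge3$. Choose $i_e$ sufficiently large, and then $i_A,i_b$ sufficiently large. Write $\bar z=\fl{z/(5^{i_z}d)}$. Then there is a chart, $(L,Ck)$-rich for $\xi$ along $\mu$, that takes
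\[
[A;b,e]\quad\text{to}\quad\prod_jT_{\sigma_j}^{k_j\bar z_j^*}\prod_jT_{\sigma_j'}^{k'_j\bar e}\,\gamma_*
\]
whenever each $z/5^{i_z}$ is an integer congruent to $\rho_z$ modulo $d$.
\end{prop}

\begin{proof}
Embed along $\gamma_*$ a cycle that covers $\beta$ many times. This chart takes $\beta$ to $\gamma_*$, and it is as rich for $\omega$ as we like by Lemma \ref{lem:rich}. Apply Proposition \ref{prop:several} to $\omega$ and $(\sigma_j')$, with $D_\omega=5^{i_e}d$ and $t_\omega=5^{i_e}\rho_e$.

The result is bundled along $\omega$, with length growing with $i_e$. Change to a spine in which $\alpha$ and $\beta$ are disjoint. Apply Lemma \ref{lem:rich}, and then Proposition \ref{prop:several} to $(\sigma_j)$, with
\[
D_\beta=5^{i_b}d,\quad t_\beta=5^{i_b}\rho_b,\qquad D_\alpha=5^{i_A},\quad t_\alpha=(5^{i_A}\rho_A-4)/d.
\]
We have $(A-4)/d=D_\alpha\bar A+t_\alpha$, so the formula holds. Return to $\Gamma$ and apply Lemma \ref{lem:rich} to $\xi$. At every stage the graph $\Sigma$, and hence the next tree, depends only on the layout.
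\end{proof}

To \emph{load} a register $z$ \emph{into $(A,b)$} means to include $\alpha$ with multiplicity $2$ and $\beta$ with multiplicity $2d$ in the family belonging to $z$. We use the following layouts. A family that is not mentioned consists of one null-homotopic curve.
\begin{itemize}
\item \emph{Restart}: load $e$ into $(A,b)$, with $\gamma_*=[4,1]$.
\item \emph{Reload}: load $b$, or $A$, or both, into $(A,b)$, with $\gamma_*=[4,1]$.
\item \emph{Refuel}: load $b$ into $(A,b)$, take $\sigma'=T_\beta^4\omega$ with multiplicity $2d$, and take $\gamma_*=[4,4]$.
\item \emph{Shift}: as in Restart, and also take $\sigma=\xi$, labeled by $b$, with an even multiplicity $k$.
\end{itemize}
We take $\rho_z=2$, except that $\rho_A=\rho_b=1$ when both $A$ and $b$ are loaded, and $\rho_b$ in Shift is specified later. Since $5$ is a primitive root modulo $d$, arbitrarily large exponents $i_z$ are available for these values whenever $z$ has a known residue modulo $d$ that is prime to $3$.

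Put $z'=2z/5^{i_z}$. When $\rho_z=2$ this equals $2d\bar z+4$, and when both registers are loaded we have $A'+b'=2d(\bar A+\bar b)+4$. So the outputs are
\begin{equation}\label{eq:moves}
\begin{aligned}
&\text{Restart: }[e';e',1],&&\text{Reload: }[y;y,1]\text{ with }y=b',\ A',\text{ or }A'+b',\\
&\text{Refuel: }[b';b',e'],\qquad&&\text{Shift: }T_\xi^{k\bar b}[e';e',1].
\end{aligned}
\end{equation}
If $\gamma_*=T_\beta^4\chi$ is used in Reload, the output is $T_\alpha^{(y-4)/d}T_\beta^y\chi$.

\subsection{Amplification}
From now on $q$ is a power of $5$, $p$ is a power of $3$ divisible by $d$, and $M$ is a power of $5$ with $M\equiv1\pmod d$. We take $t_0=4(M-1)/d$ in Proposition \ref{prop:pillow}. A pillow chart then replaces $A$ by $A/M$, provided that $M$ divides $A$. By \eqref{eq:slope}, if also $q$ divides $b$, Transfer acts by
\begin{equation}\label{eq:transfer}
[A;b,e]\longmapsto[A/M;\,b/q,\,qe].
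\end{equation}
The next lemma creates powers of $5$ in $e$ without using up $b$.

\begin{lem}\label{lem:amp}
Let $b$ be prime to $3$ and let $t\ge1$. Apply to $T_\beta^b\chi$ the operation Out $t$ times, then Switch, and then Back $t$ times. The result is $[b,e]$, where $q^t$ divides $e$ and $4be\equiv1\pmod d$.
\end{lem}

\begin{proof}
The vectors $(2bq^i,p^i)$ are primitive, so the first $t$ steps give a hook with $\mathbf s=(2bq^t,p^t)$. Switch gives the slope $\mathbf u=(x,y)$, where $y$ is even and, for a suitable choice of sign, $p^tx-2bq^ty=1$. The last $t$ steps give
\[
(p^tx,\,q^ty)=(1+2bq^ty,\,q^ty).
\]
By \eqref{eq:slope} this is $[b,e]$ with $e=-q^ty/2$. Finally, $1-4be=p^tx$ is divisible by $d$.
\end{proof}

\section{The program: proof of Theorem \ref{thm:sim}}\label{sec:program}

Fix a Conway map $g$ with modulus $m$ and multipliers $\theta_j\le5/4$. One application of $g$ will be carried out by $r$ consecutive \emph{blocks} of about $n$ pullbacks each. In a block, one pillow chart is applied repeatedly, and then one further chart is applied once. We first fix the constants and the encoding, then describe the blocks, and finally construct the map.

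\subsection{Constants}
For an integer $J$, put
\[
\ell=m(J+1),\qquad c=3\ell+10,\qquad r=6c+2\ell+3.
\]
Fix $J$ so large that $r\le2^J$. Choose integers $s_1,\dots,s_J\ge0$ whose subset sums are exactly $0,\dots,r-1$. For example, take initial powers of $2$, a remainder, and zeros. Write
\[
F(X)=\prod_{s_i>0}(1+X^{s_i})=\sum_{i=1}^r\varepsilon_iX^{i-1}.
\]
Each $\varepsilon_i$ is a positive integer, and $F(1)\le2^J$.

The layouts do not involve any numerical parameter. So the trees and constants of Propositions \ref{prop:pillow} and \ref{prop:register} are already determined. Let $C_1$ be a constant that works in Proposition \ref{prop:select} for $\sigma=\xi$ and for every list of $r(m+1)$ of these trees. Now choose, in this order:
\begin{enumerate}
\item a large power $d$ of $3$;
\item a large power $M_0$ of $5$, with $M_0\equiv1\pmod d$;
\item $B=5^\lambda$, with $\lambda$ large and sufficiently divisible;
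\item $q=5^\kappa$, with $\kappa$ large and sufficiently divisible.
\end{enumerate}
``Sufficiently divisible'' means that $B^{1/m}$, $B^{\theta_j/m}$, and $q^{1/m}$ are integer powers of $5$ congruent to $1$ modulo $d$. Let $p$ be the power of $3$ in $(q/3,q]$, and put $k=2\fl{q/(20C_1)}$. We take $M_0$ so large that Proposition \ref{prop:pillow} applies to all $M\ge qM_0$ with our value of $t_0$. Unless stated otherwise, $M=qM_0$.

The exponents $i_z$ of the register charts are chosen next. An integer $u$ is chosen last, together with the exponent $i_b$ of Shift. The notation $O(1)$ allows dependence on all of these, but not on $n$.

\subsection{Digits}
For $B$ large there is a number
\[
\eta=2^{\ell+2}\cdot5^{H}\equiv1\pmod d,\qquad B^{1/(3m)}\le\eta\le B^{2/(3m)},
\]
because $5$ is a primitive root modulo $d$. Define the \emph{program} for $n$ by
\begin{equation}\label{eq:program}
\Pi(n)=\Bigl\lfloor\frac1d\,\eta\,B^{(1+1/m)n+u-1}F(B^n)\Bigr\rfloor.
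\end{equation}
Let $n\equiv j\pmod m$ with $0\le j<m$. Put $\eta_j=\eta B^{j/m}$ and $L_i=\fl{n/m}+u+in$. Since $F(1)<d$, we have
\[
\Pi(n)=\sum_{i=1}^r\varepsilon_i\,\frac{\eta_jB^{L_i-1}-1}{d}.
\]
Read the base $B$ expansion from its lowest digit. It consists of $r$ blocks. The first has length $n+\fl{n/m}+u$, and the others have length $n$. All digits of block $i$ except the last are equal to
\[
(\varepsilon_i+\dots+\varepsilon_r)\frac{B-1}d,
\]
and the last one is
\[
(\varepsilon_{i+1}+\dots+\varepsilon_r)\frac{B-1}d+\varepsilon_i\frac{\eta_j-1}d.
\]
As $i$ and $j$ vary, this gives $r(m+1)$ digits. They are at most $2^JB/d$. They differ from each other, and from $0$, by at least $(B^{1/(3m)}-1)/d$. So we may assign a chart to the repeated digit of each block, and a chart depending on $j$ to its last digit.

\subsection{The blocks}
Call $[b;b,1]$ an \emph{input for $n$} if
\[
b\equiv4\pmod d\qquad\text{and}\qquad\val b\ge(2c+\ell+4)\kappa n.
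\]
We group the blocks into five phases and follow an input for a large $n\equiv j$ through them. If no chart is named for the last digit of a block, it gets the chart of the repeated digit. Whenever a register chart is applied below, all three registers have valuation tending to infinity with $n$. Their residues modulo $d$ are prime to $3$ and independent of $n$. So \eqref{eq:moves} applies.

\smallskip
\noindent{\bf Phase I} ($2c+\ell+2$ blocks). Apply Transfer, and end with Restart.

There are fewer than $(2c+\ell+3)n+u$ transfers. Since $\kappa$ is large compared with $\val M_0$, the valuations of $A$ and $b$ remain at least a positive multiple of $n$. By \eqref{eq:transfer}, the register $e$ becomes a power of $q$. After Restart we have $[b;b,1]$, where $b/2$ is a power of $5$ and
\begin{equation}\label{eq:pure}
\val b=\bigl(2c+\ell+2+\tfrac1m\bigr)\kappa n+\kappa u+K_j.
\end{equation}
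Here and below, $K_j$ denotes a constant that is independent of $n$ and $u$.

\smallskip
\noindent{\bf Phase II} ($\ell$ blocks). Index the blocks by pairs $(j',i)$, with $0\le j'<m$ and $0\le i\le J$. Apply Transfer with
\[
M=\begin{cases}
q^{2+1/m}B^{-(r+1/m)\theta_{j'}}&\text{if }i=0,\\
qB^{s_i\theta_{j'}}&\text{if }i>0\text{ and }s_i>0,\\
qM_0&\text{otherwise.}
\end{cases}
\]
End each block with Reload. If $j'=j$ and $i=0$, load $A$. If $j'=j$, $i>0$, and $s_i>0$, load both registers, with $i_A=i_b+s_i\theta_j\lambda$. In all other cases load $b$. In the last block use $\gamma_*=T_\beta^4\chi$.

Each block starts with $A=b$ and has $n-1$ transfers. Up to a constant power of $5$, it multiplies $b$ in the three cases by
\[
2q^{-(2+1/m)n}B^{(r+1/m)g(n)},\qquad2q^{-n}\bigl(1+B^{-s_ig(n)}\bigr),\qquad2q^{-n}.
\]
Throughout, the valuations of $A$ and $b$ are at least $(2c-2)\kappa n-O(1)$. Since $\sum s_i=r-1$, Equation \eqref{eq:pure} shows that the phase ends at $T_\alpha^{(b-4)/d}T_\beta^b\chi$, where
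\[
b=2^{\ell+1}\,5^{K_j}\,q^{(2c+1)n+u}\,B^{(1+1/m)g(n)}\,F\bigl(B^{g(n)}\bigr).
\]

\smallskip
\noindent{\bf Phase III} ($c$ blocks). Apply Out, and end with Switch.

\smallskip
\noindent{\bf Phase IV} ($c$ blocks). Apply Back, and end with Refuel.

These two phases decrease $\val A$ by less than $(2c+\frac12)\kappa n$, so enough of it remains. Lemma \ref{lem:amp} applies with $t=cn-1$. Thus $b$ is unchanged before Refuel, and $\val e\ge c\kappa n-O(1)$. Refuel multiplies $b$ and $e$ by $2$ and by constant powers of $5$, and resets $A$ to $b$.

\smallskip
\noindent{\bf Phase V} ($2c+1$ blocks). Apply Transfer, and end with Shift.

Just before Shift we have
\[
b=2^{\ell+2}\,5^{K_j}\,q^{u}\,B^{(1+1/m)g(n)}\,F\bigl(B^{g(n)}\bigr),\qquad\val e\ge(3c+1)\kappa n-O(1),
\]
and
\[
\val A\ge\bigl(\theta_j\lambda-(2c+1)\val M_0\bigr)n-O(1).
\]
The last coefficient is positive because $\lambda$ is large. In Shift we use the multiplicity $k$ fixed above, and take
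\[
\rho_b=F(1),\qquad i_b=(\kappa-\lambda)u+K_j+\lambda-H.
\]
Choose $u$ so large that this exponent is admissible in Proposition \ref{prop:register} for every $j$. Comparison with \eqref{eq:program} gives $\bar b=\Pi(g(n))$. Moreover, $\frac54(2c+\ell+4)\le3c$ by the choice of $c$. Hence $[e';e',1]$ is an input for $g(n)$ when $n$ is large. We have proved the following.

\begin{lem}\label{lem:run}
Let $n$ be large. Applied in order, the charts assigned to the digits of $\Pi(n)$ take any input for $n$ to $T_\xi^{k\Pi(g(n))}(\delta)$, where $\delta$ is an input for $g(n)$. The curve obtained at the end of Phase I depends only on $n$.
\end{lem}

\subsection{The rational map}

\begin{proof}[Proof of Theorem \ref{thm:sim}]
Apply Proposition \ref{prop:select} with $\zeta=\sigma=\xi$ and $D=kB$ to the charts assigned to the $r(m+1)$ digits. We list the digits in increasing order and take $t_i$ to be $k$ times the $i$th digit.

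We check the hypotheses. All the charts are $(C_1k,w)$-rich for $\xi$. For the pillow charts this holds by the choice of $k$, and for the register charts we take $L\ge C_1k$. We have $w\le C_2k$, with $C_2$ independent of $B$ and $q$. The bounds on the digits therefore give the three inequalities, once $d\ge2^JC_1$ and $B$ is large.

For a pillow chart the islands have bounded size, so we may take $D_i=D$. For a register chart take $D_i=kB^{a}$ with $a$ large. Such a chart is used only at the last digit of its block. For large $n$, the next $a-1$ digits all equal the repeated digit of the next block, or all vanish. They determine the class $\mathcal R_i$.

We obtain a chart bundled along $\xi$, with width $k$ and length at least $k(B^{1/(3m)}-1)/(2d)$. It is bundled on one of finitely many graphs that were determined before $B$ was chosen. For $B$ large, Proposition \ref{prop:realize} gives a rational map $f$ with the required post-critical set.

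Suppose that $t$ is the unread part of a program, and that the chart of its lowest digit takes $\delta$ to $\delta'$. Then under $f$,
\[
T_\xi^{kt}(\delta)\quad\text{pulls back to}\quad T_\xi^{k\fl{t/B}}(\delta').
\]
By Lemma \ref{lem:run}, an orbit leads in $O(n)$ steps from $T_\xi^{k\Pi(n)}$ of an input for $n$ to $T_\xi^{k\Pi(g(n))}$ of an input for $g(n)$. Let $\gamma_n$ be the curve of this orbit at the end of Phase I. It is given by an explicit formula in $n$, and some orbit leads from it to $\gamma_{g(n)}$ in $O(n)$ steps. The bound on $|\gamma_n|$ follows from the next lemma.
\end{proof}

\begin{lem}\label{lem:long}
Let $n$ be large. For each of the first $n-1$ curves of the orbit just constructed from $\gamma_n$, the reduced loop follows $\xi$ for at least $2^n$ consecutive periods. Moreover, $\gamma_n$ crosses $\xi$.
\end{lem}

\begin{proof}
Such a curve is $T_\xi^t(\delta)$, where $t\ge B^n$ and a pillow chart takes $\delta$ to a curve. So a power of the reduced loop of $\delta$ lifts to an essential loop in this chart. The lift crosses a cut and does not stay in one island, so $\delta$ crosses $\xi$. The islands have size at most $C_0$, so $\delta$ never follows $\xi$ for more than $C_0$ periods. Thus at most a bounded part of each inserted copy of $\xi^{\pm t}$ cancels.
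\end{proof}

\section{Wandering curves and undecidability}

A register machine has finitely many states and counters. In each state it either increments a counter, or tests a counter and decrements it if it is positive. The next state depends only on the current state and the outcome of the test. Such machines accept all recursively enumerable sets \cite{Min}. We use the encoding of \cite{Con}, adjusted to keep the multipliers small.

\begin{lem}\label{lem:encode}
Every register machine is simulated by a Conway map with multipliers at most $5/4$, using a bounded number of iterations for each step.
\end{lem}

\begin{proof}
Assign distinct primes $\pi_i$ to the counters. Assign distinct primes in $[X,5X/4]$ to the states, for a large $X$. Encode the state $a$ with counter values $x_i$ by $a\prod\pi_i^{x_i}$. A test leading to the state $a'$ multiplies the code by $a'/a$ or $a'/(a\pi_i)$.

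For an increment, first pass through new auxiliary states. Their primes increase by ratios at most $5/4$ until they reach some $a''\ge\pi_ia'$. There are enough primes for this when $X$ is large. Then multiply by $\pi_ia'/a''$.

Each multiplier is determined by the residue of the code modulo the product $m$ of all the primes used. On residues that do not specify exactly one state, use the multiplier $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal K\subset\mathbb N$ be recursively enumerable and not recursive. Take a register machine that keeps its input $i$ in one counter, runs a procedure accepting $\mathcal K$ on a copy of $i$, and counts the steps of this procedure in another counter. If the procedure accepts, the machine clears all counters except the input and returns to its initial state. Let $g$ be given by Lemma \ref{lem:encode}, and let $f$ be given by Theorem \ref{thm:sim}. Multiply all codes by a fixed integer that is at least $n_0$ and congruent to $1$ modulo $m$. This does not affect the simulation. Let $n(i)$ be the code of the initial configuration.

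If $i\in\mathcal K$, then $n(i)$ is periodic under $g$, so $\gamma_{n(i)}$ is periodic. The set $\mathcal K$ is infinite and $|\gamma_n|\ge2^n$, which proves (2).

Suppose that $i\notin\mathcal K$. Put $n_s=g^s(n(i))$, and let $(\delta_t)$ be the orbit through the curves $\gamma_{n_s}$. The step counter gives $n_s\ge\vartheta^s$ for some $\vartheta>1$ and all large $s$. Fix $1<\vartheta'<\vartheta$. For infinitely many $s$, the ratio $n_s/(\vartheta')^s$ exceeds all its earlier values, and then $\sum_{s'\le s}n_{s'}=O(n_s)$. For these $s$ the orbit reaches a curve of length at least $2^{n_s}$ within $O(n_s)$ steps. This is the growth statement in (1). Infinitely many curves are reachable from $\delta_0$, and each curve pulls back to finitely many curves. By K\"onig's lemma, $\delta_0$ has an infinite orbit without repetitions. This proves (1).

For (3), it remains to show that $\delta_0=\gamma_{n(i)}$ is not periodic when $i\notin\mathcal K$. Suppose that it has period $T$. For every multiple $t$ of $T$, both $\delta_0$ and $\delta_t$ are represented by components of $f^{-t}(\delta_0)$, so they have intersection number zero. By Lemma \ref{lem:long}, there are multiples $t$ of $T$ for which $\delta_t$ follows $\xi$ for arbitrarily many periods. In the universal cover of the spine, a lift of $\delta_t$ then runs along a long stretch of a lift of $\xi$. Since $\delta_0$ crosses $\xi$, some lift of $\delta_0$ crosses the middle of this stretch, and so crosses the lift of $\delta_t$. This is a contradiction. Hence $\gamma_{n(i)}$ is periodic if and only if $i\in\mathcal K$.
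\end{proof}

\end{document}
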